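# Hilbert irreducibility and small points over torsion fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Zannier's conjecture on torsion points and ramified covers for every elliptic curve over every number field. This is the elliptic analogue of the cyclotomic Hilbert irreducibility theorem of Dvornicich and Zannier. We also prove the Bogomolov property for the torsion field of every abelian variety with one supersingular place, and for every $\lambda$-adic representation of a cuspidal eigenform.

## 1. Introduction

Let $A$ be an abelian variety over a number field $k$. Checcoli and Dill [CD] proved that Galois subextensions of $k(A_{\rm tors})/k$ of finite exponent have the Northcott property. The whole field does not, since it contains all roots of unity. Two conjectures describe the finiteness that should hold in the whole field.

### Hilbert irreducibility at torsion points

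**Conjecture 1** (Zannier [Za, §2]). *Let $f:Y\to A$ be a geometrically irreducible cover. If $f(Y(k(A_{\rm tors})))$ contains a Zariski dense set of torsion points, then $f$ is birationally equivalent to an isogeny.*

The analogue for tori is a theorem of Dvornicich and Zannier [DZ]. Its proof uses Loxton's theorem on sums of roots of unity, and Zannier points out that the argument fails already for elliptic curves.

The closest previous results are the following.

- Particular torsion points $x$ that do not lift over $k(x)$ are constructed in [Za, CDJLZ].
- Bary-Soroker, Fehm and Petersen [BFP] proved that elliptic curves over $\mathbb Q$ have the weak Hilbert property over $\mathbb Q(A_{\rm tors})$. This produces points that do not lift, but does not control the torsion points.

As far as I know, Conjecture 1 has remained open in dimension one. We prove it there, over the larger field $k_A:=k^{\rm ab}(A_{\rm tors})$.

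**Theorem A.** *Let $E$ be an elliptic curve and $A$ an abelian variety over $k$. Let $f:Y\to E$ be a finite morphism over $k$, where $Y$ is a smooth projective geometrically connected curve of genus at least $2$. Then only finitely many $y\in Y(k_A)$ have torsion image $f(y)$.*

**Corollary.** *Suppose that $f$ has no nontrivial unramified subcover over $\bar k$. Then for all but finitely many torsion points $x\in E$, the fibre $f^{-1}(x)$ is irreducible over $k^{\rm ab}(E_{\rm tors})$.*

### Small points

A field has *property (B)* if the Weil height has a positive lower bound on its nonzero elements that are not roots of unity.

**Conjecture 2** (attributed to David; see [Te]). *The field $k(A_{\rm tors})$ has property (B).*

This conjecture and its Néron–Tate analogue are known for CM varieties [AZ, BS] and for elliptic curves over $\mathbb Q$ (Habegger [Ha]). Frey, Plessis and Sahu extended Habegger's work to elliptic curves over number fields with suitable supersingular primes; see [Sa]. Some modular abelian varieties are treated in [AT, Pi, CPT], under local and large-image hypotheses.

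**Theorem B.** *Suppose that $A$ has potentially good supersingular reduction at one finite place. Then $k(A_{\rm tors})$ has property (B), and the Néron–Tate height has a positive lower bound on the non-torsion points of $A(k(A_{\rm tors}))$.*

There is no condition on the dimension, the base field, the residue characteristic or the Galois image.

Amoroso and Terracini [AT] conjectured property (B) for each $\lambda$-adic representation of an eigenform, and also for the adelic one. Conti and Terracini [CT] treated $\lambda$-adic representations under a total ramification hypothesis and a normal closure hypothesis. We prove the $\lambda$-adic conjecture without them.

**Theorem C.** *For every cuspidal eigenform and every finite place $\lambda$ of its coefficient field, the field cut out by its $\lambda$-adic Galois representation has property (B).*

We do not prove Conjecture 1 in dimension at least two, or Conjecture 2 without a supersingular place.

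### Method

Suppose that a torsion point of order $N$ lifts to a point of degree $n$ on a cover. The arithmetic Hodge index theorem and adjunction force the conjugates of the lift to have logarithmic energy at most $-\frac14n\log N+O(n)$, on average over the archimedean places. So the conjugates repel each other strongly.

If the lift is defined over $k_A$, homotheties give lifts to very many independent covers, all over the same field. The energy bound then holds on all their fibre products. An even-moment inequality shows that so many configurations cannot repel simultaneously.

The use of the heat kernel to bound energies goes back to Elkies [La, VI §5]. The moment inequality is a form of Welch's bound [We]. Theorems B and C are proved separately in §6.

We use Serre's homothety theorem [Wi, Théorème 3]:

**(H)** *There is an integer $c\ge1$, depending on $A$ and $k$, such that for every $u\in\widehat{\mathbb Z}^\times$ some element of $\mathrm{Gal}(\bar k/k)$ acts on $A_{\rm tors}$ as $u^c$.*

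Such an element is central in $\mathrm{Gal}(k_A/k)$.

## 2. Preparations for Theorem A

We may enlarge $k$. The maximal unramified subcover of $f$ is an isogeny $E'\to E$, for a suitable origin on $E'$. Replace $E$ by $E'$ and $A$ by $A\times E'$. We may thus assume:

- $f$ has degree $d_0\ge2$ and no nontrivial unramified subcover over $\bar k$;
- $E$ is a factor of $A$ and has good or split multiplicative reduction everywhere;
- $E$ is the base change of a curve $E_0$ over $k_0=\mathbb Q(j(E))$.

Fix an invariant differential $\omega\neq0$. For each embedding $\iota:k\to\mathbb C$, it identifies $E_\iota(\mathbb C)$ with a flat torus. Let $\mathcal E/O_k$ be the minimal regular model.

Choose a primitive element $T$ of $k(Y)/k(E)$. Choose an effective divisor on $\mathcal E$ that dominates the polar divisors of the coefficients of its minimal polynomial. If $h$ is a local equation of this divisor, the minimal polynomial of $hT$ has regular coefficients. The discriminants of these local polynomials define an effective divisor $\mathcal D$ on $\mathcal E$. Let $B\subset E(\bar k)$ be the support of its generic fibre. Then $f$ is étale outside $B$.

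In §§2–3, $C$ denotes constants depending only on these data.

The height attached to $\mathcal D$ is bounded on torsion points. Hence, for a finite extension $F/k$ and a torsion point $P\in E(F)\setminus B$,

$$
(\mathcal D\cdot P)_{\rm fin}+\sum_{\kappa:F\to\mathbb C}\log^+\frac1{\operatorname{dist}(P_\kappa,B_\kappa)}\le C[F:k]. \tag{1}
$$

The intersection is computed on $\operatorname{Spec}O_F$. Both terms on the left are nonnegative.

Write $\operatorname{rd}F=|\operatorname{disc}F|^{1/[F:\mathbb Q]}$.

**Lemma 2.1.** *If $E(F)$ contains a point $x$ of order $N$, then $\log\operatorname{rd}F\ge\frac14\log N-C$.*

*Proof.* We have $\operatorname{End}_{k_0}E_0=\mathbb Z$, because in the CM case $k_0$ has a real embedding. Distinct Galois-stable cyclic subgroups of $E_0$ therefore have quotients that are not $k_0$-isomorphic. By Shafarevich's theorem there are only finitely many such subgroups.

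The conjugates of $x$ over $k_0$ generate a group $H\cong\mathbb Z/N\times\mathbb Z/M$ with $M\mid N$. The subgroup $MH$ is stable and cyclic of order $N/M$, so $M\ge N/C$.

The Weil pairing $e_N$ maps $H\times H$ onto $\mu_M$. So for each $p^a\Vert M$ there are conjugates $x',x''$ of $x$ with $\mu_{p^a}\subset k_0(x')k_0(x'')$.

The function $\delta_p(L)=\operatorname{ord}_p(\operatorname{disc}L)/[L:\mathbb Q]$ increases in extensions. It is subadditive under composita, since the different of a compositum divides the product of the differents. Thus

$$
2\delta_p(F)\ge2\delta_p(k_0(x))\ge\delta_p(\mathbb Q(\mu_{p^a}))=a-\frac1{p-1}.
$$

The right side is at least $a/2$ unless $p^a=2$. Multiply by $\log p$ and sum. ∎

For a finite set $\mathcal M$ of positive integers, let $q:Z_{\mathcal M}\to E$ be the normalization of the fibre product of the covers $[m]^*Y$, $m\in\mathcal M$. It has degree $d_0^{|\mathcal M|}$ and is étale outside $\bigcup_m[m]^{-1}B$. There its points are the tuples $(x,(y_m))$ with $f(y_m)=mx$.

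**Lemma 2.2.** *Suppose that the elements $m$ of $\mathcal M$ are pairwise coprime, are coprime to $d_0!$, and satisfy $m^2>|B||\mathcal M|$. Then $Z_{\mathcal M}$ is geometrically connected.*

*Proof.* Work over $\mathbb C$. Let $\Gamma$ be the monodromy group of $f$, and let $\Gamma^0$ be the normal subgroup generated by inertia. The orbits of $\Gamma^0$ define an unramified subcover, so $\Gamma^0$ is transitive.

The monodromy group of $[m]^*Y$ is a normal subgroup of $\Gamma$ whose index divides $m^2$. It therefore equals $\Gamma$.

Fix $m\in\mathcal M$. For $m'\neq m$ in $\mathcal M$, a fibre of $[m]$ meets a fibre of $[m']$ in at most one point. So for each $b\in B$ there is a point of $[m]^{-1}(b)$ outside all the sets $[m']^{-1}B$.

Small loops around these points generate a normal subgroup of the fundamental group of $E\setminus\bigcup_{m'\in\mathcal M}[m']^{-1}B$. It acts through $\Gamma^0$ on the $m$-th factor of the fibre of $q$, and trivially on the other factors. Since this holds for every $m$, the monodromy of $q$ is transitive. ∎

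## 3. An arithmetic upper bound for the energy

Let $X$ be a connected finite branched cover of a flat torus. Give it the pulled-back metric, of total area $V$. Let $g(z,z')$ be the symmetric Green function defined by

$$
\Delta g(z,\cdot)=2\pi(V^{-1}-\delta_z),\qquad \int_Xg(z,\cdot)=0.
$$

At an unramified point put $g^*(z)=\lim_{z'\to z}\big(g(z,z')+\log\operatorname{dist}(z,z')\big)$. The *energy* of distinct unramified points $z_1,\dots,z_n$ is

$$
W=\sum_{a\ne b}g(z_a,z_b)+\sum_ag^*(z_a).
$$

**Proposition 3.1.** *Assume that $Z=Z_{\mathcal M}$ is geometrically connected. Let $z\in Z(\bar k)$ lie over a torsion point $x$ with $mx\notin B$ for all $m\in\mathcal M$. Put $F=k(z)$ and $n=[F:k]$. Let $W_\iota$ be the energy of the $n$ conjugates of $z$ in $Z_\iota(\mathbb C)$. Then*

$$
\log\operatorname{rd}F+\frac1{n[k:\mathbb Q]}\sum_{\iota:k\to\mathbb C}W_\iota\le C(1+|\mathcal M|).
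$$

The constant does not depend on the sizes of the elements of $\mathcal M$.

*Proof.* Let $N$ be the order of $x$ and let $e=\deg q$.

**Step 1: a model of $E$.** Blow up all nodes of the reduced bad fibres of $\mathcal E$, and repeat. After finitely many rounds we obtain a regular model $\mathcal E'$ on which $[N]$ and all $[m]$, $m\in\mathcal M$, extend to morphisms $\mathcal E'\to\mathcal E$.

Indeed, under Tate uniformization $\mathcal E$ is the toric model given by subdividing $\mathbb R$ at the integers. The blow-ups give the successive Farey subdivisions. The map $u\mapsto u^m$ extends as soon as all points of $\frac1m\mathbb Z$ are vertices.

A fibre component of multiplicity $s$ has coefficient $s-1$ in the relative canonical divisor of $\mathcal E'/\mathcal E$. This follows by induction from $(s-1)+(s'-1)+1=(s+s')-1$. Therefore

$$
\operatorname{div}_{\mathcal E'}(\omega)\le\operatorname{div}(a_0)
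$$

for a positive integer $a_0$ independent of the number of blow-ups.

**Step 2: a model of $Z$.** Let $\mathcal Z_1$ be the normalization of $\mathcal E'$ in $k(Z)$, and let $\mathcal Z\to\mathcal Z_1$ be its minimal desingularization. Let $\mathcal K$ be the divisor of $q^*\omega$ as a rational section of $\omega_{\mathcal Z/O_k}$. We claim that

$$
\mathcal R:=q^*\Big(\operatorname{div}_{\mathcal E'}(\omega)+\sum_m[m]^*\mathcal D\Big)-\mathcal K\ \ge0.
$$

Let $R$ be the local ring of $\mathcal E'$ at a point of codimension one. Pulling back the local polynomials of §2 gives monic polynomials $\Phi_m\in R[X]$ with roots $T_m\in k(Z)$. The ring $\bigotimes_mR[X]/(\Phi_m)$ is an order in $k(Z)$, and its trace dual is generated by $\prod_m\Phi_m'(T_m)^{-1}$.

So the different of the integral closure divides $\prod_m\Phi_m'(T_m)$, and hence $\prod_m\operatorname{disc}\Phi_m$. It follows that the negative part $\mathcal R_-$ of $\mathcal R$ is supported on curves contracted in $\mathcal Z_1$.

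By minimality, every such curve $\Theta$ satisfies $\mathcal K\cdot\Theta\ge0$ [Li, §9.3], so $\mathcal R\cdot\Theta\le0$. Thus $0\ge\mathcal R\cdot\mathcal R_-\ge-\mathcal R_-^2$. The intersection form is negative definite on contracted curves, so $\mathcal R_-=0$. This proves the claim.

Let $\mathcal S$ be the closure of $z$ in $\mathcal Z$. It is not a component of $\mathcal R$ or of $\mathcal K$. Step 1, the claim and (1) give

$$
(\mathcal K\cdot\mathcal S)_{\rm fin}\le C(1+|\mathcal M|)n. \tag{2}
$$

**Step 3: adjunction.** Let $\overline{\mathcal S}$ be the line bundle $\mathcal O(\mathcal S)$ with the metric $-\log\|1\|=\sum_ag(z_a,\cdot)$ at each $\iota$. Its curvature is a multiple of the area form, and $g$ has mean zero. Hence $\overline{\mathcal S}^2$ is the arithmetic degree of $\overline{\mathcal S}$ restricted to $\mathcal S$.

Write $\mathcal S=\operatorname{Spec}O$, where $O$ is an $O_k$-order in $F$. The residue identifies $\omega_{\mathcal Z/O_k}(\mathcal S)|_{\mathcal S}$ with the trace dual $O^\vee$.

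Let $s$ be the rational section of $\mathcal O(\mathcal S)|_{\mathcal S}$ for which $q^*\omega\otimes s$ has residue $1$. Its finite degree is $\log[O^\vee:O]-(\mathcal K\cdot\mathcal S)_{\rm fin}$. At $z_a$ it equals $1/\zeta$, where $\zeta$ is the flat coordinate centred at $z_a$. So its archimedean degree is $\sum_\iota W_\iota$.

Since $[O^\vee:O]\ge[O_F^\vee:O_F]$, we obtain

$$
\overline{\mathcal S}^2\ge n[k:\mathbb Q]\log\frac{\operatorname{rd}F}{\operatorname{rd}k}-(\mathcal K\cdot\mathcal S)_{\rm fin}+\sum_\iota W_\iota. \tag{3}
$$

**Step 4: the Hodge index theorem.** Let $\overline{\mathcal L}_0$ be the line bundle of the zero section of $\mathcal E$, with a fixed metric of translation-invariant curvature. Put $\overline{\mathcal L}=([N]\circ q)^*\overline{\mathcal L}_0$. It has generic degree $eN^2$, and its curvature is a multiple of the area form. Since $Nx=0$, the projection formula gives

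$$
\overline{\mathcal L}\cdot\overline{\mathcal S}=c_1n,\qquad \overline{\mathcal L}^2=c_2eN^2,
$$

where $c_1$ and $c_2$ depend only on $\overline{\mathcal L}_0$.

All conjugates of $z$ lie over $E[N]$, so $\theta:=n/(eN^2)\le1$. The class $\overline{\mathcal S}-\theta\overline{\mathcal L}$ has generic degree zero. By the theorem of Faltings and Hriljac [Fa, La], its square is at most zero. Hence

$$
\overline{\mathcal S}^2\le\theta n(2c_1-c_2)\le Cn.
$$

Combine this with (2) and (3). ∎

## 4. A lower bound for the average energy

Let $\mathbb T$ be a flat torus and let $X_1,\dots,X_K\to\mathbb T$ be branched covers of degree $d$. Let $x_1,\dots,x_n\in\mathbb T$ lie outside all their branch loci; repetitions are allowed. Choose lifts $z_{i,a}\in X_i$ of $x_a$.

Fix an even integer $j$ with $2\le j\le K$. For each $j$-element subset $J\subset\{1,\dots,K\}$, let $X_J$ be the normalized fibre product of the $X_i$ with $i\in J$. Assume that $X_J$ is connected and that its $n$ points $(z_{i,a})_{i\in J}$ are distinct.

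Let $W_J$ be the energy of these points. Let $\rho_{J,a}$ be the minimum of $1$ and the distance from $x_a$ to the branch locus of $X_J$. Write $\mathbb E$ for the average over $J$.

**Proposition 4.1.** *If $K^{j/2}\ge n^2$, then*

$$
\mathbb E\,W_J\ge-\frac j{2d}\,n\log n-8\,\mathbb E\sum_a\log\frac1{\rho_{J,a}}-Cn,
$$

*where $C$ depends only on $\mathbb T$ and $j$.*

We need an elementary inequality.

**Lemma 4.2.** *For $\eta_1,\dots,\eta_K\in[-1,1]$ we have $\mathbb E\prod_{i\in J}\eta_i\ge-C_jK^{-j/2}$.*

*Proof.* Put $s_l=\sum_i\eta_i^l$. By Newton's identities, $j!\sum_J\prod_{i\in J}\eta_i$ equals $s_1^j$ plus a fixed linear combination of terms $s_1^rs_{l_1}\cdots s_{l_u}$. In these terms $r<j$, all $l_\nu\ge2$, and $u\le(j-r)/2$.

Write $s_1=\xi\sqrt K$ and use $|s_l|\le K$. The expression is at least

$$
K^{j/2}\Big(\xi^j-C_j\sum_{r<j}|\xi|^r\Big).
$$

The bracket is bounded below in terms of $j$, because $j$ is even. Divide by $j!\binom Kj\gg_jK^j$. ∎

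*Proof of Proposition 4.1.* Constants depend only on $\mathbb T$ and $j$.

**Step 1: the heat kernel.** Let $\nu^t_{x,x'}$ be the Brownian bridge measure on paths in $\mathbb T$ from $x$ to $x'$ in time $t$, for the generator $\frac12\Delta$. Its total mass is the heat kernel of $\mathbb T$. For $t\le1$ this is at most $\frac1{2\pi t}+C$.

Fix $J$, and write $z_a$ for the given points of $X_J$. Brownian motion almost surely avoids the finite branch locus, so it lifts to $X_J$. The lifted process preserves mass and has a symmetric transition density $p_t(z,z')$. This density is the bridge measure of the set of paths whose lift from $z$ ends at $z'$. Let $P_t$ be the corresponding semigroup.

Let $\mathsf G$ be the operator with kernel $g$, and let $\Pi_0$ be the projection onto constants. For a smooth function $\varphi$, the function $\mathsf G\varphi$ is bounded and satisfies $\frac12\Delta\mathsf G\varphi=-\pi(1-\Pi_0)\varphi$. Dynkin's formula gives

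$$
\mathsf G-P_s\mathsf G=\pi\int_0^s(P_t-\Pi_0)\,dt.
$$

The right side is self-adjoint, so $\mathsf G$ commutes with $P_s$. Also $\mathsf G\ge0$, since its quadratic form is a Dirichlet integral. Therefore

$$
g(z,z')=\pi\int_0^1\big(p_t(z,z')-V^{-1}\big)\,dt+g_1(z,z'),
$$

where $g_1$ is the kernel of $P_{1/2}\mathsf GP_{1/2}$. It is positive semidefinite, and continuous away from the branch fibres.

Let $z'$ be at a small distance $r$ from $z_a$. Then $p_t(z_a,z')-\frac1{2\pi t}e^{-r^2/2t}$ is bounded for $t\le1$, because the two kernels differ only through paths that leave a fixed disc. Moreover, as $r\to0$,

$$
\pi\int_0^1\frac{e^{-r^2/2t}}{2\pi t}\,dt+\log r\longrightarrow\frac{\log2-\gamma}2>0,
$$

where $\gamma$ is Euler's constant. It follows that

$$
W_J\ge\pi\int_0^1\Big(H_J(t)-\frac n{2\pi t}\Big)dt,\qquad H_J(t):=\sum_{a,b}p_t(z_a,z_b)-\frac{n^2}V. \tag{4}
$$

**Step 2: small times.** Put $\varepsilon_a=e^{-\rho_{J,a}^2/t}$. Call a loop at $x_a$ *short* if it lifts to a loop in $\mathbb C$ that stays at distance less than $\rho_{J,a}$ from its starting point. A short loop lifts to a loop in each $X_i$ with $i\in J$.

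A real Brownian bridge of duration $t$ exceeds $s$ with probability $e^{-2s^2/t}$. Apply this to both coordinates and both signs, with $s=\rho_{J,a}/\sqrt2$. The short loops then have mass at least $(1-4\varepsilon_a)/(2\pi t)$. Hence

$$
H_J(t)-\frac n{2\pi t}\ge-\frac4{2\pi t}\sum_a\varepsilon_a-Cn^2. \tag{5}
$$

**Step 3: larger times.** Put $\varphi_t=\sum_ap_{t/2}(z_a,\cdot)$. Then $H_J(t)=\|(1-\Pi_0)\varphi_t\|^2$.

An unramified fibre of $X_J$ is a product of $j$ sets of size $d$. Let $\mathsf A_i$ be the operator that averages over the $i$-th factor, and put $\Pi=\prod_{i\in J}(1-\mathsf A_i)$. This is an orthogonal projection that kills constants. It commutes with $P_t$, because path lifting acts by a bijection on each factor separately. Therefore

$$
H_J(t)\ge\|\Pi\varphi_t\|^2=\sum_{a,b}\int\prod_{i\in J}\Big(\chi_i^{ab}-\frac1d\Big)\,d\nu^t_{x_a,x_b}.
$$

Here $\chi_i^{ab}$ equals $1$ if the lift of the path from $z_{i,a}$ ends at $z_{i,b}$, and $0$ otherwise.

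Neither $\chi_i^{ab}$ nor the bridge measure depends on $J$. We may therefore apply Lemma 4.2 to each path. For $t\le1$, the terms with $a\ne b$ contribute on average at least

$$
-Cn^2K^{-j/2}/t\ge-C/t.
$$

For $a=b$, the integrand equals $(1-1/d)^j\ge1-j/d$ on short loops. It is at least $-1$ on the other loops, whose mass is at most $4\varepsilon_a/(2\pi t)+C$. Hence

$$
\mathbb E\,H_J(t)-\frac n{2\pi t}\ge-\frac1{2\pi t}\Big(\frac{jn}d+8\,\mathbb E\sum_a\varepsilon_a\Big)-Cn-\frac Ct. \tag{6}
$$

**Step 4: integration.** Average (4) over $J$. Use (5) for $t\le1/n$ and (6) for $1/n\le t\le1$. Since

$$
\int_0^1e^{-\rho^2/t}\,\frac{dt}t\le2\log\frac1\rho+1\qquad(0<\rho\le1),
$$

the proposition follows. ∎

## 5. Proof of Theorem A and its corollary

*Proof of Theorem A.* Take $c$ as in (H). Put $\epsilon=1/(100c)$ and $j=2400c$. Choose an integer $b$ such that $d:=d_0^b\ge100j$. These numbers are now fixed, and constants may depend on them.

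Let $y\in Y(k_A)$, and suppose that $x=f(y)$ has large finite order $N$. Put $F=k(y)$ and $n=[F:k]$. Then $n\le d_0N^2\le N^3$.

Put $K=\lceil N^{\epsilon/2}\rceil$, so that $K^{j/2}\ge N^6\ge n^2$. For large $N$, the interval $(N^\epsilon/2,N^\epsilon]$ contains at least $bK$ primes $\ell\nmid N$. From the integers $m=\ell^c$, form disjoint sets $\mathcal M_1,\dots,\mathcal M_K$ of size $b$. Each such $m$ is at most $N^{1/100}$.

For each $m$, (H) gives a central element $\sigma_m\in\mathrm{Gal}(k_A/k)$ with $\sigma_mx=mx$. The point $y_m=\sigma_my$ has the same stabilizer as $y$. Thus

$$
k(y_m)=F,\qquad f(y_m)=mx.
$$

The point $mx$ has order $N$, so it lies outside $B$ when $N$ is large.

Let $X_i=Z_{\mathcal M_i}$, a cover of degree $d$, with the point $z_i=(x,(y_m)_{m\in\mathcal M_i})$. For $|J|=j$ we have $X_J=Z_{\mathcal M_J}$, where $\mathcal M_J=\bigcup_{i\in J}\mathcal M_i$ has the fixed size $bj$. For large $N$, this curve is geometrically connected by Lemma 2.2. Its point $(z_i)_{i\in J}$ has field of definition exactly $F$.

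For each $\iota:k\to\mathbb C$, the $n$ embeddings of $F$ extending $\iota$ therefore give data as in §4. The branch locus of $X_J$ lies in $\bigcup_{m\in\mathcal M_J}[m]^{-1}B$, so

$$
\log\frac1{\rho_{J,a}}\le\frac{\log N}{100}+\sum_{m\in\mathcal M_J}\log^+\frac1{\operatorname{dist}(mx_a,B_\iota)}.
$$

By (1), the last term contributes at most $Cn$ when summed over $a$ and $\iota$.

Now average Proposition 3.1 over $J$ and insert Proposition 4.1. We obtain

$$
\log\operatorname{rd}F\le\frac j{2d}\log n+\frac8{100}\log N+C\le\frac1{10}\log N+C.
$$

Lemma 2.1 gives $\log\operatorname{rd}F\ge\frac14\log N-C$. So $N$ is bounded, which proves the theorem. ∎

*Proof of the corollary.* Enlarge $k$ so that the geometric Galois closure $\widetilde Y\to E$ and its group $\Gamma$ of automorphisms are defined over $k$. Let $\tilde y$ lie over a torsion point $x$ outside the branch locus.

The $\mathrm{Gal}(\bar k/k_E)$-orbit of $\tilde y$ is $\Gamma_x\tilde y$ for a subgroup $\Gamma_x\subset\Gamma$. So $\widetilde Y/\Gamma_x$ has a $k_E$-point over $x$.

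Apply Theorem A to the finitely many quotients of $\widetilde Y$ of genus at least $2$. For all but finitely many $x$, the curve $\widetilde Y/\Gamma_x$ has genus one, and so is unramified over $E$. Then $\Gamma_x$ contains the normal subgroup generated by inertia. That subgroup is transitive on the fibre of $f$. ∎

## 6. Small points

The argument builds on three known ideas: raising to $p$-power exponents to sharpen congruences [ADZ], Habegger's descent using a central element [Ha], and the use of Sen's theorem in [CT]. The new point is to descend along the Lie ideal generated by inertia, and then to use Frobenius on the quotient.

Notation from §§2–5 is no longer in force. Fix a place $v\mid p$ of $k$ and an embedding $\bar k\subset\bar k_v$.

Let $\mathbb G$ be either $\mathbb G_m$ or an abelian variety with good reduction at $v$, written additively. Let $\|P\|$ be the Weil height in the first case, and the square root of an ample symmetric Néron–Tate height in the second. This is a Galois-invariant seminorm that vanishes exactly on torsion.

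For $0<r<1$, let $U_r\subset\mathbb G(\bar k_v)$ be the group of points congruent to the origin modulo $\{\beta:|\beta|\le r\}$.

**Lemma 6.1.** *Given $r<1$ and $\delta>0$, there is $\epsilon>0$ with the following property. If $P\in\mathbb G(\bar k)$ has $\|P\|<\epsilon$, and a proportion at least $\delta$ of its conjugates over $k$ lie in $U_r$, then $P$ has $p$-power order.*

*Proof.* The formal group law gives $pU_r\subset U_{r\max(|p|,r)}$. So for any $r'>0$ there is $s$ with $p^sU_r\subset U_{r'}$.

Suppose $Q=p^sP\ne0$. Use fixed $v$-integral affine coordinates centred at the origin. Some coordinate of $Q$ is nonzero and has height at most $C(1+\|Q\|^2)$. A proportion at least $\delta$ of its conjugates have absolute value at most $r'$. The product formula gives

$$
\delta\log(1/r')\le C'(1+\|Q\|^2).
$$

Choose $r'$ so that the left side exceeds $2C'$, and take $\epsilon=p^{-s}$. ∎

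Let $L/k$ be Galois, with group $G$ a closed subgroup of $\mathrm{GL}_d(\mathbb Z_p)\times G'$ for a profinite group $G'$. Call the projections $\rho$ and $\rho'$. Let $I\subset G$ be the inertia group at $v$, and let $\phi\in G$ be a Frobenius lift.

Put $\mathfrak g=\operatorname{Lie}\rho(G)$ and $\mathfrak i=\operatorname{Lie}\rho(I)$. Let $\mathfrak n$ be the ideal of $\mathfrak g$ spanned by the $G$-conjugates of $\mathfrak i$.

**Proposition 6.2.** *Assume that:*

1. *$\rho'(I)=1$, and $\rho'(\phi)$ is central in $\rho'(G)$;*
2. *$\phi$ acts trivially on $\mathfrak g/\mathfrak n$;*
3. *some central $\sigma\in G$ acts on the $p$-power torsion of $\mathbb G(L)$ as an integer $a\ge2$;*
4. *the Frobenius endomorphism of the reduction of $\mathbb G$ is an integer $b\ge2$.*

*Then $\|P\|$ has a positive lower bound on the non-torsion points of $\mathbb G(L)$.*

Condition 4 is automatic for $\mathbb G_m$.

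*Proof.* **Step 1: a filtration.** Let $\mathfrak n_0$ and $\mathfrak i_0$ be the intersections of $\mathfrak n$ and $\mathfrak i$ with $M_d(\mathbb Z_p)$. Put $N_n=\exp(p^n\mathfrak n_0)$.

The Lie algebra of $\ker\rho'$ contains $\mathfrak n$. So for large $n$, the group $N_n$ is a normal subgroup of $G$, and $I_n:=I\cap N_n=\exp(p^n\mathfrak i_0)$. Put $L_n=L^{N_n}$. Then $L=\bigcup_nL_n$.

Choose $s\ge1$ such that $p^{s-1}\mathfrak n_0$ lies in the sum of the conjugates of $\mathfrak i_0$. For large $n$, the logarithm identifies the groups $N_{n-s}/N_n$ and $p^{n-s}\mathfrak n_0/p^n\mathfrak n_0$, compatibly with $G$. Hence:

- (a) $N_{n-1}$ lies in the group generated by $N_n$ and the conjugates of $I_{n-s}$;
- (b) each element of $I_{n-s}$ has at most $p^{sd^2}$ conjugates in $G/N_n$.

**Step 2: a uniform congruence.** We claim that there is $r<1$ such that, for all large $n$,

$$
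\tau P-P\in U_r\qquad\text{for all }\tau\in I_{n-s},\ P\in\mathbb G(L_n). \tag{7}
$$

This is trivial if $I$ is finite. Otherwise, work over the completed maximal unramified extension of $k_v$, and let $e$ be its absolute ramification index. Sen's theorem [Se] holds for perfect residue fields (see [Te, §4.2]). It gives a constant $c$ such that, in the upper numbering and for large $n$,

$$
I^{ne+c}\subset I_n\subset I^{ne-c}.
$$

Put $\Gamma=I/I_n$ and $u=(n-s)e-c$. Then the image of $\tau$ lies in $\Gamma^u$, and $|\Gamma^{u-1}|\le C$ with $C$ independent of $n$. The lower index corresponding to $u$ is

$$
\int_0^u[\Gamma:\Gamma^t]\,dt\ge[\Gamma:\Gamma^{u-1}]\ge|\Gamma|/C.
$$

Hence $|\tau\beta/\beta-1|\le|p|^{1/(eC)}$ for every $\beta\in L_n^\times$. This gives (7) for both kinds of $\mathbb G$.

Fix $n_0$ so large that Steps 1 and 2 hold for all $n\ge n_0$.

**Step 3: descent.** Let $n\ge n_0$, $\tau\in I_{n-s}$ and $R\in\mathbb G(L_n)$. If $\gamma$ centralizes $\tau$ in $G/N_n$, then $\gamma(\tau R-R)=\tau\gamma R-\gamma R$ lies in $U_r$.

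By (b) and Lemma 6.1, $\tau R-R$ has $p$-power order whenever $\|R\|$ is below a threshold independent of $n$. Applying this to the conjugates of $R$ gives the same conclusion for every conjugate of $\tau$.

Now let $P\in\mathbb G(L)$ have sufficiently small norm, and put $R=\sigma P-aP$. Then

$$
\|P\|\le\|R\|\le(a+1)\|P\|.
$$

Let $n\ge n_0$ be minimal with $R\in\mathbb G(L_n)$, and suppose $n>n_0$. Let $\tau$ be conjugate to an element of $I_{n-s}$, and put $T=\tau P-P$. Since $\sigma$ is central,

$$
\sigma T-aT=\tau R-R.
$$

The right side has $p$-power order. Hence $\|T\|=a\|T\|$, and $T$ is torsion. By condition 3, the left side then has order prime to $p$. So both sides vanish.

By (a), $R$ is fixed by $N_{n-1}$, contradicting minimality. Thus $R\in\mathbb G(L_{n_0})$.

**Step 4: Frobenius.** The Lie group $\rho(G)/N_{n_0}$ has Lie algebra $\mathfrak g/\mathfrak n$. By conditions 1 and 2, the centralizer of $\phi$ in $G/N_{n_0}$ is open. Let $\delta>0$ be its Haar measure.

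The group $I_{n_0}$ is open in $I$, so the valuation on $L_{n_0}$ is discrete. By condition 4, there is a fixed $r'<1$ such that $\phi R'-bR'\in U_{r'}$ for all $R'\in\mathbb G(L_{n_0})$. For $\mathbb G_m$ we require here that $R'$ be a unit. By discreteness, the proportion of conjugates of $R$ that are not units is $O(\|R\|)$.

So if $\|R\|$ is small enough, a proportion at least $\delta/2$ of the conjugates of $\phi R-bR$ lie in $U_{r'}$. By Lemma 6.1 this point is torsion. Hence $\|R\|=b\|R\|$, so $\|P\|=0$. ∎

*Proof of Theorem B.* Enlarge $k$ so that $A$ has good reduction at $v$ and the Frobenius endomorphism of the reduction is an integer $b\ge2$. Take $L=k(A_{\rm tors})$. Let $\rho$ be the action on $T_pA$, and let $\rho'$ be the action on the torsion of order prime to $p$. We apply Proposition 6.2 to $\mathbb G_m$ and to $A$.

Conditions 1 and 4 follow from good reduction and the choice of $b$. By (H), a central element acts on $A[p^\infty]$ as $(1+p)^c$. By the Weil pairing it acts on $\mu_{p^\infty}$ as $(1+p)^{2c}$. This gives condition 3.

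As a representation of the decomposition group, $\mathfrak g/\mathfrak n$ is a subquotient of $\operatorname{End}(V_pA)$. It is therefore crystalline. Its linearized crystalline Frobenius is the identity, because that operator is scalar on $D_{\rm cris}(V_pA)$.

Since $\mathfrak i\subset\mathfrak n$, inertia acts on $\mathfrak g/\mathfrak n$ through a finite group. A crystalline representation with this property is unramified. For an unramified representation, the linearized crystalline Frobenius is conjugate to $\phi^{-1}$ after extending scalars. This gives condition 2. ∎

*Proof of Theorem C.* In weight one the field is a number field. In higher weight, the representation $\rho_0$ is irreducible (Ribet) and has distinct Hodge–Tate weights at the prime $p$ below $\lambda$ (Faltings). In particular, inertia at $p$ has infinite projective image.

Let $\chi$ be the $p$-adic cyclotomic character. Take $\rho=\rho_0\oplus\chi$, viewed over $\mathbb Q_p$, and $G'=1$. Conditions 1 and 4 hold for $\mathbb G_m$.

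Since $\rho$ is semisimple, $\mathfrak g=\mathfrak z\oplus\mathfrak s$, with $\mathfrak z$ the centre and $\mathfrak s$ semisimple. Enlarge the base field so that $G$ centralizes $\mathfrak z$.

Suppose $\mathfrak s\ne0$. The centralizer of a nonscalar $2\times2$ matrix is commutative. So $\mathfrak s$ is simple, and $\mathfrak z$ acts by scalars in $\rho_0$. Hence $\mathfrak i\not\subset\mathfrak z$, which forces $\mathfrak n\supset\mathfrak s$.

In all cases, then, $\mathfrak g/\mathfrak n$ is a quotient of $\mathfrak z$. This gives condition 2.

The derivative of $\chi$ is nonzero and vanishes on $\mathfrak s$. So the centre of $G$ has open image under $\chi$, and this image contains an integer $a\ge2$. This gives condition 3, and Proposition 6.2 applies. ∎
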